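# False Discovery Rate Control via Debiased Lasso for Arbitrary Subgaussian Designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study variable selection when the number of predictors $p$ is proportional to the sample size $n$ and the coefficients need not be sparse. For independent samples, debiasing theory in this regime has required covariates that are Gaussian or behave as if they were. We remove this requirement. We fit the Lasso with a ridge term of any fixed positive size, and debias it after correcting each residual by its own leverage. For every subgaussian design with a known, well-conditioned second-moment matrix, the resulting procedure asymptotically controls the directional false discovery rate (FDR), and we determine its power. The response may be nonlinear and heteroskedastic. The correction must vary across observations: with any scalar correction, including the degrees-of-freedom adjustment, the false discovery proportion can be arbitrarily close to one.

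The proofs rest on a structure theorem. Every random vector whose one-dimensional projections have uniformly integrable squares is equivalent, to any prescribed accuracy, to a Gaussian mixture with a bounded number of components. The same mixture reproduces the optimal value of every penalized least squares problem on a bounded set, convex or not.

## 1 Introduction

Many studies record thousands of candidate variables on a comparable number of subjects and end with a list of variables declared relevant. The false discovery rate [BH95] is the usual measure of how far such a list can be trusted. Knockoffs control it when $n$ exceeds $p$ [BC15] or when the full law of the covariates is known [CFJL18]. Debiasing [ZZ14, vdG+14, JM14a] takes another route: it corrects the Lasso so that its coordinates become approximately Gaussian.

Javanmard and Javadi [JJ19] turned debiasing into a selection rule, called FCD, which controls the directional FDR. For subgaussian designs they allow $s_0=o(\sqrt n/(\log p)^2)$ nonzero coefficients. For Gaussian designs with known covariance they allow $s_0=o(n/(\log p)^4)$. Both results also restrict the precision matrix. For Gaussian designs, a degrees-of-freedom adjustment makes debiasing work even when $s_0$, $n$ and $p$ are proportional [JM14b, BZ23, CMW23].

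General subgaussian designs have been left behind. The obstacle is real, since Gaussian predictions already fail for scale mixtures of Gaussians [EK18]. A recent survey lists the extension of exact asymptotics to broader designs among the central open problems of the field [M+26].

In this paper we show that, for least squares, mixing is the *only* way in which Gaussian predictions can fail. We then construct a debiased estimator that adapts to the mixture without estimating it.

### 1.1 Problem Formulation

We observe i.i.d. copies $(x_i,y_i)$, $i\le n$, of $(x,y)\in\mathbb R^p\times\mathbb R$, whose law may change with $n$. The matrix $X$ has rows $x_i^{\mathsf T}$. Put
$$\Sigma=\mathbb E[xx^{\mathsf T}],\qquad \Omega=\Sigma^{-1},\qquad \theta_0=\Omega\,\mathbb E[xy].$$
Thus $\theta_0$ is the best linear predictor, and it is the usual coefficient vector if a linear model holds. Let $S=\mathrm{supp}(\theta_0)$ and $s_0=|S|$.

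**Assumption A.** For a fixed constant $K$:

- the ratio $p/n$ and the eigenvalues of $\Sigma$ lie in $[1/K,K]$;
- $\|x\|_{\psi_2}\le K$ and $\mathbb Ey^4\le K$;
- $\mathrm{Var}(y\mid x)\ge 1/K$ almost surely.

For a selected set $\widehat S$ with declared signs $\widehat{\mathrm{sign}}_j$, and with $\mathrm{sign}(0)=0$, define
$$\mathrm{FDP}_{\rm dir}=\frac{|\{j\in\widehat S:\widehat{\mathrm{sign}}_j\ne \mathrm{sign}(\theta_{0,j})\}|}{|\widehat S|\vee1},\qquad \mathrm{FDR}_{\rm dir}=\mathbb E\,\mathrm{FDP}_{\rm dir}.$$
The power is the expected fraction of $S$ that is selected with the correct sign.

### 1.2 Contributions and Outline of the Paper

**Controlling directional FDR.** Section 2 describes the procedure. Section 3.1 shows that, under Assumption A alone, the debiased estimator is asymptotically Gaussian and the directional FDR is controlled.

**Characterizing the power.** Section 3.2 gives an asymptotically exact power formula. Section 3.3 shows that no scalar correction is valid over this class of designs.

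**Reducing every design to a Gaussian mixture.** Section 4 contains the central result, Theorem 4.1, and derives from it exact asymptotics for our estimator. The theorem assumes no independence between coordinates, no concentration of norms or quadratic forms, and no central limit theorem for projections.

Proofs are in Section 5 and the Appendix.

The results have limits. We need $p\asymp n$, a positive ridge term, and knowledge of $\Omega$ up to a vanishing error in operator norm. The Gaussian approximation describes the coordinates collectively and does not certify a prespecified one. We give no convergence rates. In particular, the very sparse regime with $p\gg n$ treated in [JJ19] is not covered.

**Techniques.** The mixture comes from the weak regularity lemma [FK99], applied to the kernel $\langle z,z'\rangle^2/n$. The main new step, Lemma 5.2, shows that the remaining non-Gaussian directions have small entropy. It is inspired by the low-complexity gradients of [CD16, Eld18], and uses a variational bound in the style of [Zhi24].

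Several other ideas are borrowed. Splitting a vector into a structured and a Gaussian-like part goes back to [OT18] for independent entries. Our Lindeberg argument follows [KM11, MS22]. The function-space construction of the fixed point follows [CMW23], and the leave-one-out analysis builds on [EK18, RM20, AZRM24].

### 1.3 Further Related Work

Gaussian universality of regularized least squares is known for independent entries [OT18, HS23] and for independent blocks [LS24]. For dependent entries, [ASH19, GAH24, KS26] treat convex problems under concentration assumptions on quadratic functions of the rows. Montanari and Saeed [MS22] allow nonconvex problems, but assume that projections on all admissible directions are asymptotically normal.

The closest works concern mixtures. Seddik et al. [SLTC20] prove a spectral equivalence with Gaussian mixtures for mixtures of concentrated vectors. Dandi et al. [D+23] and Ghane et al. [GAH24] compare optimization problems for a *given* mixture, whose components are assumed to satisfy a central limit theorem or concentration of quadratic forms. In Theorem 4.1 the existence of the mixture is a conclusion.

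Corrections to Gaussian equivalence are obtained for random features in [W+25] and for concentrated designs in [YLTL26]; see also [ZLTL26]. The hybrid rows in our proof resemble the conditional Gaussian model of [W+25].

### 1.4 Notations

We write $|v|$ for the Euclidean norm, and $\|A\|$, $\|A\|_F$, $\|A\|_*$ for the operator, Frobenius and nuclear norms. The subgaussian norm is $\|x\|_{\psi_2}=\sup_{|v|=1,m\ge1}m^{-1/2}(\mathbb E|\langle x,v\rangle|^m)^{1/m}$. The standard normal distribution function is $\Phi$, and $G(t)=2(1-\Phi(t))$. The letters $g,g'$ denote independent standard Gaussian vectors. "W.h.p." means with probability tending to one.

Constants $C$ depend only on $K$ and the penalty parameters. We use standard Gaussian inequalities and subgaussian bounds from [Ver18]. In particular, under Assumption A, $\|X\|\le C\sqrt n$ w.h.p., and $\mathbb Ee^{|x|^2/C}\le e^{Cp}$.

## 2 The Leverage-Corrected FCD Procedure

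### 2.1 Debiasing Lasso

Fix $\lambda,\mu>0$. Let $\widehat\theta$ minimize
$$\mathcal C(\theta)=\frac1{2n}\sum_{i}(y_i-\langle x_i,\theta\rangle)^2+\mathrm{Pen}(\theta),\qquad \mathrm{Pen}(\theta)=\frac{\lambda}{\sqrt n}\|\theta\|_1+\frac\mu2|\theta|^2 .$$
Let $I=\mathrm{supp}(\widehat\theta)$ and $r_i=y_i-\langle x_i,\widehat\theta\rangle$. Define
$$h_i=x_{i,I}^{\mathsf T}(X_I^{\mathsf T}X_I+n\mu\,\mathrm I)^{-1}x_{i,I},\qquad \widetilde r_i=\frac{r_i}{1-h_i},\qquad \widehat\theta^{\rm d}=\widehat\theta+\frac1n\Omega X^{\mathsf T}\widetilde r .$$
The $\widetilde r_i$ are the approximate leave-one-out residuals of [RM20]. Replacing every leverage $h_i$ by their average gives the degrees-of-freedom adjustment.

### 2.2 Test Statistics and a Data Dependent Threshold

We studentize with an analogue of the HC3 variance estimator [MW85]:
$$\widehat\Gamma_{jj}=\frac1n\sum_i(\Omega x_i)_j^2\,\widetilde r_i^{\,2},\qquad T_j=\frac{\sqrt n\,\widehat\theta^{\rm d}_j}{\widehat\Gamma_{jj}^{1/2}},$$
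with $T_j=0$ if $\widehat\Gamma_{jj}=0$. Let $R(t)=|\{j:|T_j|\ge t\}|$. Fix a level $q\in(0,1)$ and a cap $\bar t<\infty$. The selection rule is a capped Benjamini–Hochberg rule, as in [JJ19].

- **Step 1.** Compute $t_0=\inf\{t\in[0,\bar t\,]:pG(t)\le qR(t)\}$. If this set is empty, select nothing.
- **Step 2.** Otherwise select $\widehat S=\{j:|T_j|\ge t_0\}$ and declare the signs of the $T_j$.

## 3 Main Results

### 3.1 Control of Directional False Discovery Rate

With $(x,y)$ independent of the sample, define
$$\Gamma=\mathbb E\big[(y-\langle x,\widehat\theta\rangle)^2\,\Omega xx^{\mathsf T}\Omega\big].$$
This is the sandwich covariance, with the out-of-sample residual in place of the noise.

**Theorem 3.1.** *Under Assumption A, for every sequence of 1-Lipschitz functions $\varphi:\mathbb R^p\to\mathbb R$,*
$$\varphi(\widehat\theta^{\rm d})-\mathbb E\varphi\big(\theta_0+\Gamma^{1/2}g/\sqrt n\big)\to0\quad\text{and}\quad \frac1p\sum_j|\widehat\Gamma_{jj}-\Gamma_{jj}|\to0$$
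*in probability.*

**Theorem 3.2.** *Under Assumption A, the procedure satisfies $\limsup \mathrm{FDR}_{\rm dir}\le q$. Moreover, $\mathbb P(\mathrm{FDP}_{\rm dir}\le q+\varepsilon)\to1$ for every $\varepsilon>0$.*

These statements hold along every sequence of laws satisfying Assumption A, and hence uniformly over that class. The cap may therefore tend to infinity slowly. They also remain true with any $\widehat\Omega$ such that $\|\widehat\Omega-\Omega\|\to0$ in probability, because $\|X\|$ and $|\widetilde r|$ are $O_P(\sqrt n)$.

**Examples.** The subgaussian class is closed under arbitrary mixing. It thus contains pooled populations with different correlation patterns, covariates with bounded random volatilities, and designs in which randomly missing blocks are filled with zeros. Up to a change of $K$, it is also closed under conditioning on events of constant probability, as in selected samples. In general, quadratic forms do not concentrate in these examples.

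### 3.2 Power Analysis

Put $\nu_j=\sqrt n|\theta_{0,j}|/\sqrt{\Gamma_{jj}}$. If $\theta_0\neq0$, there is a unique $t_*>0$ with
$$pG(t_*)=q\sum_{j}\big[\Phi(\nu_j-t_*)+\Phi(-\nu_j-t_*)\big].$$

**Theorem 3.3.** *Under Assumption A, if $\limsup t_*<\bar t$, then $t_0-t_*\to0$ in probability and*
$$\mathrm{Power}=\frac1{s_0}\sum_{j\in S}\Phi(\nu_j-t_*)+o(1).$$

**Corollary 3.4.** *Let $t_1=\sqrt{2\log(2p/(qs_0))}$ and $u\ge0$. If $\limsup t_1<\bar t$ and $\nu_j\ge t_1+u$ for all $j\in S$, then $\liminf\mathrm{Power}\ge\Phi(u)$.*

This is the detection threshold of [JJ19], with $\Gamma_{jj}$ in place of $\sigma^2\Omega_{jj}$.

### 3.3 Failure of Scalar Corrections

**Proposition 3.5.** *Fix $\lambda,\mu,L,\delta>0$ and $q\in(0,1)$. There is a sequence of linear models with $p=n\to\infty$, $\Sigma=\mathrm I$, $|\theta_0|=1$ and independent $\mathsf N(0,1)$ noise, satisfying Assumption A with an absolute constant $K$, for which the following holds w.h.p. For every $\omega\ge0$ and all $\sigma_j\in(0,L]$, the level-$q$ Benjamini–Hochberg rule applied to*
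$$\sqrt n\,\big(\widehat\theta+\omega X^{\mathsf T}r/n\big)_j/\sigma_j$$
*has false discovery proportion at least $1-\delta$.*

This covers unadjusted debiasing and the degrees-of-freedom adjustment, even with robust standard errors.

## 4 Reduction of Arbitrary Designs to Gaussian Mixtures

### 4.1 The Structure Theorem

Fix $K$ and a function $\varpi(M)$ that tends to zero as $M\to\infty$. Let $\mathcal Z_n$ be the class of random vectors $z\in\mathbb R^d$, $d\le Kn$, such that for all $|v|\le1$ and all $M$,
$$\mathbb E\langle z,v\rangle^2\le1,\qquad \mathbb E\big[\langle z,v\rangle^2\,\mathbb 1\{\langle z,v\rangle^2>M\}\big]\le\varpi(M).$$
A uniform bound on any moment of order greater than two gives the second condition.

A *label* is a random variable $c\in\{1,\dots,k\}$ defined jointly with $z$. Let $\pi_c$ be the class probabilities and $Q_c=\mathbb E[zz^{\mathsf T}\mid c]$. The *defect* of the label is
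$$\sup_{\|A\|\le1}\ \frac1n\,\mathbb E\big|z^{\mathsf T}Az-\mathrm{tr}(AQ_c)\big| .$$
Let $Z$ have $n$ i.i.d. rows distributed as $z$. Let $Z^{\rm G}$ have $n$ i.i.d. rows from $\sum_c\pi_c\mathsf N(0,Q_c)$. For a nonempty subset $\mathcal T$ of the unit ball and any $f:\mathcal T\to\mathbb R$ bounded below, put
$$\mathcal M(Z;\mathcal T,f)=\inf_{v\in\mathcal T}\big\{|Zv|^2/n+f(v)\big\}.$$

**Theorem 4.1.**

*(a) For every $\kappa>0$ there is $\pi_0=\pi_0(\kappa,K,\varpi)>0$ such that every $z\in\mathcal Z_n$ has a label $c=c(z)$ with defect at most $\kappa$ and $\min_c\pi_c\ge\pi_0$.*

*(b) For every $\varepsilon>0$ there is $\kappa=\kappa(\varepsilon,K,\varpi)>0$ such that, for every fixed $\pi_0>0$,*
$$\mathbb P\big(|\mathcal M(Z;\mathcal T,f)-\mathcal M(Z^{\rm G};\mathcal T,f)|>\varepsilon\big)\to0 .$$
*The convergence is uniform over $z\in\mathcal Z_n$, over labels with defect at most $\kappa$ and $\min_c\pi_c\ge\pi_0$, and over all $(\mathcal T,f)$.*

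The mixture has at most $1/\pi_0$ components, whatever the dimension, and does not depend on $(\mathcal T,f)$. By scaling, the bounds on the second moment and on the radius can be any constants. Taking $z=(x,y)$ and $v=(-\theta,1)$ covers the Lasso, best subset selection, concave penalties and rank constraints on bounded parameter sets, with no model for $y$. Taking $f=0$ covers restricted minimum singular values.

### 4.2 Exact Asymptotics of the Estimator

Return to Assumption A. Fix $\kappa$ and let $c=c(x)$ be given by Theorem 4.1(a). Put
$$\Sigma_c=\mathbb E[xx^{\mathsf T}\mid c],\qquad R_c(\theta)=\mathbb E[(y-\langle x,\theta\rangle)^2\mid c]\ \ge 1/K .$$
Let $\xi_c\sim\mathsf N(0,\Sigma_c/(n\pi_c))$ be independent. Given positive numbers $\tau_c,\zeta_c$, define the sequence model
$$b=\sum_c\pi_c\zeta_c\tau_c\xi_c,\qquad \theta^*=\arg\min_\theta\Big\{\frac12\sum_c\pi_c\zeta_cR_c(\theta)-\langle b,\theta\rangle+\mathrm{Pen}(\theta)\Big\}.\tag{1}$$
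With $B=\mathbb E[\partial\theta^*/\partial b]$, the fixed point equations are
$$\tau_c^2=\mathbb ER_c(\theta^*),\qquad 1/\zeta_c=1+\mathrm{tr}(\Sigma_cB)/n .\tag{2}$$

Below, constants $C$ never depend on $\kappa$, although $o(1)$ terms may. We write $U\approx V$ if $\lim_{\kappa\to0}\limsup_n\mathbb P(|U-V|>\varepsilon)=0$ for every $\varepsilon>0$.

**Lemma 4.2.** *For large $n$, $\mathrm{tr}\,\Sigma_c\le Cn$, and (2) has a solution with $\mathbb E|\theta^*|^2\le C$, $1/C\le\zeta_c\le1$ and $\mathbb E\langle\xi_c,\theta^*\rangle=\tau_c(1-\zeta_c)$.*

Fix this solution. For deterministic weights $|\omega_c|\le C$, define
$$s_c=\pi_c\zeta_c\big(\tau_c\xi_c-\tfrac12\nabla R_c(\theta^*)\big),\qquad s_\omega=\sum_c\omega_cs_c,\qquad \widehat s_\omega=\frac1n\sum_i\omega_{c_i}x_ir_i .$$
Let $r_{[c]}$ be the restriction of $r$ to the observations in class $c$.

**Theorem 4.3.** *For 1-Lipschitz functions $\varphi:\mathbb R^{2p}\to\mathbb R$, which may depend on $n$ and $\kappa$,*
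$$\varphi(\widehat\theta,\widehat s_\omega)\approx\mathbb E\varphi(\theta^*,s_\omega),\qquad \sum_c\big|\,|r_{[c]}|^2/n-\pi_c\zeta_c^2\tau_c^2\big|\approx0 .$$

This explains the procedure. Class $c$ shrinks its residuals by a factor $\zeta_c$, and the weights $\omega_c=1/\zeta_c$ undo the shrinkage:
$$\theta^*+\Omega s_\omega=\theta_0+\Omega\sum_c\pi_c\tau_c\xi_c\sim\mathsf N(\theta_0,\Gamma_\kappa/n),\qquad \Gamma_\kappa=\sum_c\pi_c\tau_c^2\,\Omega\Sigma_c\Omega.\tag{3}$$
The leverages estimate these weights without knowledge of the labels.

## 5 Proof of Main Theorems

### 5.1 Proof of Theorem 4.1(a)

We use the weak regularity lemma [FK99] in the following form. Let $z,z'$ be i.i.d. and let $W(z,z')$ take values in $[0,M]$. For each $\delta>0$ there is a partition of the sample space into at most $k(M,\delta)$ sets, and a kernel $\overline W$ constant on products of these sets, such that $|\mathbb E[(W-\overline W)F(z)F(z')]|\le\delta$ whenever $|F|\le1$.

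Take $W=\langle z,z'\rangle^2/n$. The variable $|z'|^2/n$ is at most $K$ times an average of squared coordinates, so it is uniformly integrable. Conditioning on $z'$ shows that $W$ is too. Choose $M$ with $\mathbb E(W-M)_+\le\delta$, and apply the lemma to $W\wedge M$ to obtain a label $c$.

Given $\|A\|\le1$, let $F_0$ be the sign of $z^{\mathsf T}Az-\mathrm{tr}(AQ_c)$, and let $F=(F_0-\mathbb E[F_0\mid c])/2$. Since $\mathbb E[F\mid c]=0$, the kernel $\overline W$ contributes nothing, and
$$\|\mathbb E[Fzz^{\mathsf T}]\|_F^2=n\,\mathbb E[WF(z)F(z')]\le2n\delta .$$
Hence
$$\mathbb E|z^{\mathsf T}Az-\mathrm{tr}(AQ_c)|=2\,\mathrm{tr}(A\,\mathbb E[Fzz^{\mathsf T}])\le2n\sqrt{2K\delta}.$$

Finally, merge all classes of probability below $\pi_0$ into the largest class. Their union $E$ has probability at most $k\pi_0$. For any $Y$ and any function $m$, we have $\mathbb E|Y-\mathbb E[Y\mid c]|\le2\mathbb E|Y-m(c)|$. Take $m$ to be the old conditional mean of the surviving class. The new defect is then at most
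$$4\sqrt{2K\delta}+2\,\mathbb E[(|z|^2/n+kK)\mathbb 1_E].$$
Choose $\delta$ and then $\pi_0$ small. ∎

### 5.2 Proof of Theorem 4.1(b)

Throughout, $\pi_0$ affects only how large $n$ must be. Note that $k\le1/\pi_0$ and $\|Q_c\|\le1/\pi_0$. A squared projection of a row of $Z^{\rm G}$ is distributed as $\mathbb E[\langle z,v\rangle^2\mid c]\,\chi_1^2$. It is therefore uniformly integrable, with a modulus determined by $\varpi$.

**Lemma 5.1.** *For every $\varepsilon>0$ there is $\gamma=\gamma(\varepsilon,\varpi)>0$ such that $\mathbb P(\mathcal M\le\mathbb E\mathcal M-\varepsilon)\le e^{-\gamma n}$, for both designs and all $(\mathcal T,f)$.*

We always have $\mathcal M\ge\inf f\ge\mathbb E\mathcal M-1$. The lemma thus gives $\mathbb E|\mathcal M-\mathbb E\mathcal M|=2\mathbb E(\mathbb E\mathcal M-\mathcal M)_+\to0$, so it suffices to compare expectations.

The classes with $\mathrm{tr}\,Q_c>Ln$ have total probability at most $K/L$. Setting $z=0$ on them does not increase the defect. Restoring one row at a time shows that, for either design, this changes $\mathbb E\mathcal M$ by at most $\sup_{|v|\le1}\mathbb E[\langle z,v\rangle^2\mathbb 1\{\mathrm{tr}\,Q_c>Ln\}]$. This is small for large $L=L(\varepsilon,K,\varpi)$. We may therefore assume that $\mathrm{tr}\,Q_c\le Ln$ for all $c$.

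#### 5.2.1 The non-Gaussian directions have small entropy

For $a\in\mathbb R^d$ define
$$D_c(a)=\mathbb E\big[(z-\mathrm iQ_ca)\,e^{\mathrm i\langle a,z\rangle}\mid c\big]\in\mathbb C^d .$$
This vanishes identically for the Gaussian mixture.

**Lemma 5.2.** *Let $R\ge1$ and $\eta,\delta>0$. Suppose the defect $\kappa$ is small enough in terms of $(R,\eta,\delta,L,K,\varpi)$, and $n$ is large. Then there is a set $\mathcal V$ of at most $e^{\delta n}$ points such that every $|v|\le1$ can be written as $v=v_0+u$, with $v_0\in\mathcal V$ and*
$$|u|\le1,\qquad\sup_{|a|\le R}\mathbb E|\langle u,D_c(a)\rangle|\le\eta,\qquad \mathbb E|u^{\mathsf T}Q_cv_0|\le\eta .\tag{4}$$

*Proof.* For complex class weights $\psi$, put $D^\psi(a)=\mathbb E[\psi_cD_c(a)]$. Let
$$\mathcal D=\{\mathrm{Re}\,D^\psi(a):|a|\le R,\ \|\psi\|_\infty\le1\}.$$
The supremum in (4) equals $\sup_{D\in\mathcal D}\langle u,D\rangle$. Since $\mathbb Ezz^{\mathsf T}\preceq\mathrm I$, every complex random variable $Y$ satisfies
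$$|\mathbb E[zY]|^2\le\mathbb E|Y|^2 .\tag{5}$$
Together with $Q_ca=\mathbb E[z\langle z,a\rangle\mid c]$, this gives $|D^\psi(a)|\le(1+|a|)\|\psi\|_\infty$.

*Step 1: $D^\psi(a)$ can be recovered from a very noisy copy of $a$.* Fix a large $s$ and let $w\sim\mathsf N(0,s^2\mathrm I/n)$. Put $\widetilde\psi_c=\psi_c\exp(s^2\mathrm{tr}\,Q_c/2n)$, so that $|\widetilde\psi_c|\le\Lambda:=e^{s^2L/2}$. We claim that
$$\sup_{|a|\le R,\ \|\psi\|_\infty\le1}\mathbb E_w|D^{\widetilde\psi}(a+w)-D^\psi(a)|^2\le\epsilon(\kappa)+o(1),\tag{6}$$
where $\epsilon(\kappa)\to0$ as $\kappa\to0$, independently of $\pi_0$.

For the mean, Gaussian integration gives
$$\mathbb E_wD^{\widetilde\psi}(a+w)=\mathbb E\Big[\widetilde\psi_c\,e^{\mathrm i\langle a,z\rangle}e^{-s^2|z|^2/2n}\Big(z-\mathrm iQ_ca+\frac{s^2}nQ_cz\Big)\Big].$$
The last summand contributes $o(1)$. Let $\Delta=e^{-s^2|z|^2/2n}-e^{-s^2\mathrm{tr}Q_c/2n}$. Then $|\Delta|\le1$ and $\mathbb E|\Delta|\le s^2\kappa/2$. By (5), the mean differs from $D^\psi(a)$ by at most
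$$\Lambda s\sqrt\kappa+\Lambda R\inf_M\big(Ms^2\kappa+\varpi(M)\big)^{1/2}+o(1).$$

For the variance, the Jacobian of $D^{\widetilde\psi}$ at any point $a'$ is
$$\mathrm i\,\mathbb E\big[\widetilde\psi_ce^{\mathrm i\langle a',z\rangle}(zz^{\mathsf T}-Q_c)\big]+\mathbb E\big[\widetilde\psi_ce^{\mathrm i\langle a',z\rangle}Q_ca'z^{\mathsf T}\big].$$
The second matrix is a sum of $k$ rank-one matrices, with total Frobenius norm at most $\Lambda k|a'|/\pi_0$. The real and imaginary parts of the first have the form $N=\mathbb E[Y(zz^{\mathsf T}-Q_c)]$ with $Y$ real and $|Y|\le\Lambda$. Thus $\|N\|\le2\Lambda$, and by the definition of the defect,
$$\|N\|_F^2=\mathbb E\big[Y\big(z^{\mathsf T}Nz-\mathrm{tr}(NQ_c)\big)\big]\le2\Lambda^2n\kappa .$$
The Gaussian Poincaré inequality bounds the variance by $8\Lambda^2s^2\kappa+o(1)$. This proves (6).

*Step 2: $\mathcal D$ has small Gaussian width.* Let $H_\psi(a')$ be the projection of $\mathrm{Re}\,D^{\widetilde\psi}(a')$ on the ball of radius $1+R$. By (6), $\mathbb E_wH_\psi(a+w)$ is within $\sqrt{\epsilon(\kappa)}+o(1)$ of $\mathrm{Re}\,D^\psi(a)$.

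Let $\Psi$ be a $1/s$-net of the weights in supremum norm. Its size is bounded in $n$. The relative entropy of $a+w$ with respect to $w$ is $n|a|^2/2s^2$. The Donsker–Varadhan inequality gives, for $t>0$, $\psi\in\Psi$ and $|a|\le R$,
$$t\langle g,\mathbb E_wH_\psi(a+w)\rangle\le\frac{nR^2}{2s^2}+\log\sum_{\psi'\in\Psi}\mathbb E_we^{t\langle g,H_{\psi'}(w)\rangle}.$$
By Jensen's inequality, the last term has expectation at most $\log|\Psi|+t^2(1+R)^2/2$. Optimizing over $t$ and adding the approximation errors,
$$\frac1{\sqrt n}\,\mathbb E\sup_{D\in\mathcal D}\langle g,D\rangle\le\frac{(1+R)(R+\sqrt K)}{s}+\sqrt{K\epsilon(\kappa)}+o(1).$$
Choose $s$ large and then $\kappa$ small. By Sudakov's minoration, $\mathcal D$ has an $\eta/2$-net $\mathcal N\subset\mathcal D$ with $n^{-1}\log|\mathcal N|$ as small as we wish.

*Step 3: greedy decomposition.* Start from $v_0=0$. Suppose $u=v-v_0$ has norm at most one but violates (4). Then $\langle u,D\rangle>\eta/2$ for some $D$ that lies in $\mathcal N$ or equals $\mathbb E[\psi_cQ_c]v_0$ for some $\psi\in\{\pm1\}^k$. In either case $|D|\le1+R$.

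Add $\eta D/(2(1+R)^2)$ to $v_0$. This decreases $|u|^2$ by at least $\eta^2/(4(1+R)^2)$. The process stops within $J=4(1+R)^2/\eta^2$ steps, and it can reach at most $(|\mathcal N|+2^k+1)^J\le e^{\delta n}$ points. ∎

#### 5.2.2 Finite sets

Let $\mathcal T$ have at most $e^{L'n}$ points, with $L'$ fixed. For $v_0\in\mathcal V$, the *cell* of $v_0$ consists of those $v\in\mathcal T$ for which $u=v-v_0$ satisfies (4). We first compare the two designs on one cell.

View a row as the process $U(v)=\langle z,v\rangle$ on the cell. Define the hybrid row
$$U'(v)=\langle z,v_0\rangle+\langle Q_c^{1/2}g,v-v_0\rangle .$$
Take $v^1,\dots,v^m$ in the cell and $t\in\mathbb R^m$. Put $t_+=\sum_lt_l$, $u=\sum_lt_l(v^l-v_0)$ and $a_\alpha=t_+v_0+\alpha u$. Let $\phi_c$ be the characteristic function of $z$ given $c$. Then
$$\frac{d}{d\alpha}\Big[\phi_c(a_\alpha)e^{-(1-\alpha^2)u^{\mathsf T}Q_cu/2}\Big]=e^{-(1-\alpha^2)u^{\mathsf T}Q_cu/2}\Big[\mathrm i\langle u,D_c(a_\alpha)\rangle-t_+\,u^{\mathsf T}Q_cv_0\,\phi_c(a_\alpha)\Big].$$
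Integrate over $\alpha\in[0,1]$ and average over $c$. Since $|a_\alpha|\le2\|t\|_1$, condition (4) gives
$$\Big|\mathbb Ee^{\mathrm i\sum_lt_lU(v^l)}-\mathbb Ee^{\mathrm i\sum_lt_lU'(v^l)}\Big|\le\eta\big(\|t\|_1+\|t\|_1^2\big)\quad\text{if }2\|t\|_1\le R .\tag{7}$$

Replace the minimum over the cell by
$$-\frac1{\beta n}\log\sum_v\exp\Big(-\beta\sum_iU_i(v)^2-\beta nf(v)\Big),$$
at a cost of at most $L'/\beta$. Now swap rows for hybrid rows one at a time. Given the other rows, the contribution of a row is $Y/n$, where
$$Y=-\beta^{-1}\log W,\qquad W=\int e^{-\beta U(v)^2}\rho(dv),$$
and $\rho$ is a probability measure on the cell.

By Jensen's inequality, $0\le Y\le\int U^2d\rho$. Truncating $Y$ at a large level $M$ therefore changes its mean by an arbitrarily small amount, uniformly in $\rho$ and for both kinds of rows. The variable $Y\wedge M$ is a continuous function of $W\in[0,1]$, so it is uniformly close to a fixed polynomial in $W$. Finally, with $t\sim\mathsf N(0,2\beta\,\mathrm I_m)$,
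$$\mathbb EW^m=\int\mathbb E\,e^{\mathrm i\sum_lt_lU(v^l)}\,d\rho^{\otimes m}.$$
By (7), the swap changes this moment by at most $\eta\,\mathbb E(\|t\|_1+\|t\|_1^2)+2\mathbb P(2\|t\|_1>R)$.

Choose $\beta$, then $M$ and the polynomial, and then $R$ and $\eta$. The expected minima for the original and hybrid rows then differ by at most $\varepsilon$. The same argument applies to $Z^{\rm G}$ and its own hybrid, since (4) also holds for the mixture.

It remains to compare the two hybrids. Given the labels, class $c$ contributes $|w_c+G_c(v-v_0)|^2$, where $w_c$ is the class-$c$ part of $Zv_0$ or of $Z^{\rm G}v_0$. The Gaussian block $G_c$ is independent of $w_c$ and invariant under rotations on the left. We may thus couple the two hybrids so that they share the blocks $G_c$ and their vectors $w_c$ point in the same direction.

By the law of large numbers, $|w_c|^2/n-\pi_cv_0^{\mathsf T}Q_cv_0\to0$ in $L^1$ for both designs. The two versions of $w_c$ therefore have mean squared distance $o(n)$. Since $\mathbb E\|G_c\|^2=O(n)$, the expected minima of the hybrids differ by $o(1)$.

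Now take $\delta<\gamma(\varepsilon,\varpi)$ in Lemma 5.2. Lemma 5.1 and a union bound show that, for either design, $\mathbb E\mathcal M(\cdot\,;\mathcal T,f)$ is within $\varepsilon+o(1)$ of the smallest expected minimum over a cell. This proves the comparison for finite sets, with error $4\varepsilon+o(1)$. By scaling, it holds in any ball of fixed radius.

#### 5.2.3 General sets

**Lemma 5.3.** *If $\mathrm{tr}\,Q_c\le Ln$ for all $c$, then $\mathbb E\|Z^{\rm G}\|^2\le(2L+3)n$ for large $n$.*

Consider the lattice $(\alpha/\sqrt d)\mathbb Z^d$ for a small $\alpha$. Form $\mathcal T_0\subset\mathcal T$ by choosing, in each lattice cube that meets $\mathcal T$, a point where $f$ is within $\alpha$ of its infimum on that cube. Let $\mathcal T_1$ consist of the lattice points within distance $\alpha$ of $\mathcal T$, and put $f_1(v')=\inf\{f(v):v\in\mathcal T,\ |v-v'|\le\alpha\}$. Both sets have at most $(C/\alpha)^d$ points.

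Rounding the coordinates of $v\in\mathcal T$ independently and without bias gives $v'\in\mathcal T_1$ with $\mathbb E_{v'}|Zv'|^2\le|Zv|^2+\alpha^2\|Z\|_F^2/d$. Hence
$$\mathbb E\mathcal M(Z;\mathcal T_1,f_1)-\alpha^2\le\mathbb E\mathcal M(Z;\mathcal T,f)\le\mathbb E\mathcal M(Z;\mathcal T_0,f).$$
For $Z^{\rm G}$, these three expected values differ by $O(\alpha(L+1))$, by Lemma 5.3. Choose $\alpha$ in terms of $\varepsilon$ and $L$, and apply Section 5.2.2 to $\mathcal T_0$ and $\mathcal T_1$. ∎

### 5.3 Proof of Theorem 4.3

We use the convex Gaussian min-max theorem [TOH15, Theorem 3] in the following form. Let $W$ be a standard Gaussian matrix, $Q\succeq0$, $\mathcal T$ compact and $f$ continuous. Put
$$M_1=\min_{\mathcal T}\Big\{\frac{|WQ^{1/2}v|^2}{2n}+f(v)\Big\},\qquad M_2=\min_{\mathcal T}\Big\{\frac{(|g'||Q^{1/2}v|+\langle g,Q^{1/2}v\rangle)_+^2}{2n}+f(v)\Big\}.$$
Then $\mathbb P(M_1<t)\le2\mathbb P(M_2\le t)$. If $\mathcal T$ and $f$ are convex, also $\mathbb P(M_1>t)\le2\mathbb P(M_2\ge t)$. (Singular $Q$ and an unbounded dual variable are obtained as limits.) The new term in $M_2$ is convex, so the theorem can be applied to $k$ independent blocks in turn, at the cost of a factor $2^k$; compare [A+24].

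Define the convex functions
$$\widehat A_c(\theta)=\frac1{2n}\sum_{i:c_i=c}(y_i-\langle x_i,\theta\rangle)^2,\qquad A_c(\theta)=\frac{\pi_c}2\big(\sqrt{R_c(\theta)}-\langle\xi_c,\theta\rangle\big)_+^2 .$$

*Transfer principle.* Let $\alpha_c\in[1/2,2]$ and $\eta\in[0,1]$. Let $\mathcal T$ be a compact subset of a ball of radius $C$, and let $f$ be continuous. Consider
$$\min_{(\theta,u)\in\mathcal T}\Big\{\sum_c\alpha_c\widehat A_c(\theta+\eta\omega_cu)+f(\theta,u)\Big\}$$
and its *auxiliary* version, with $A_c$ in place of $\widehat A_c$. For every $\varepsilon>0$ and all small enough $\kappa$, any deterministic lower bound that holds w.h.p. for the auxiliary value holds w.h.p. for the original value, up to $\varepsilon$. For convex problems the same is true of upper bounds.

To see this, apply Theorem 4.1(b) to $z=\sqrt{\alpha_c}\,(x,y,\eta\omega_cx)$ and $v=(-\theta,1,-u)$. A quadratic form in $z$ combines three fixed quadratic forms in $x$ with bounded class-dependent coefficients, plus terms in $y$ of mean size $O(\sqrt n)$. The defect is thus at most $C\kappa+o(1)$. Then apply the min-max theorem to each class. The resulting terms equal $\alpha_cA_c+o_P(1)$, uniformly on bounded sets.

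*The auxiliary objective near $\theta^*$.* For fixed $\kappa$, the vectors $\xi_c$, $\theta^*$ and $s_c$ are $O(n^{-1/2})$-Lipschitz functions of a standard Gaussian vector. Their Lipschitz functions therefore concentrate, and so do their inner products, by polarization. Lemma 4.2 gives $\mathbb E|s_\omega|^2\le C$ and
$$A_c(\theta^*)=\tfrac12\pi_c\zeta_c^2\tau_c^2+o_P(1),\qquad|\nabla A_c(\theta^*)+s_c|=o_P(1).$$
Uniformly over bounded $\Delta$, we then have
$$-o_P(1)\le A_c(\theta^*+\Delta)-A_c(\theta^*)+\langle s_c,\Delta\rangle\le2\pi_c\big(\Delta^{\mathsf T}\Sigma_c\Delta+\langle\xi_c,\Delta\rangle^2\big)+o_P(1).\tag{8}$$
The lower bound is convexity. For the upper bound, note that $\sqrt{R_c}$ changes by at most $(\Delta^{\mathsf T}\Sigma_c\Delta)^{1/2}$ and exceeds its tangent by at most $\Delta^{\mathsf T}\Sigma_c\Delta/(2\sqrt{R_c(\theta^*)})$. Now expand the square and use $\zeta_c\le1$.

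We record two more facts. First, $\sum_cs_c\in\partial\mathrm{Pen}(\theta^*)$ by (1). Second, the Gram matrix of the vectors $\sqrt{\pi_c}\,\xi_c$ is $\mathrm{diag}(\mathrm{tr}\,\Sigma_c/n)+o_P(1)$. Hence w.h.p. $\sum_c\pi_c\langle\xi_c,u\rangle^2\le C|u|^2$ for all $u$.

*First claim.* Let
$$\widehat P(\theta,u)=\sum_c\widehat A_c(\theta+\eta\omega_cu)+\mathrm{Pen}(\theta)+\frac\eta2|u|^2,$$
and let $P$ be its auxiliary version. Put
$$m=\frac12\sum_c\pi_c\zeta_c^2\tau_c^2+\mathbb E\,\mathrm{Pen}(\theta^*),\qquad m_\eta=m-\frac\eta2\mathbb E|s_\omega|^2 .$$
Work on a ball of radius $C$ that w.h.p. contains $(\theta^*,s_\omega)$ and $(\widehat\theta,\widehat s_\omega)$. Such a ball exists because $\mathcal C(\widehat\theta)\le\mathcal C(0)$. By (8) and the strong convexity of $\mathrm{Pen}$,
$$P(\theta,u)\ge m_\eta+\frac\mu2|\theta-\theta^*|^2+\frac\eta2|u-s_\omega|^2-o_P(1),\qquad P(\theta^*,s_\omega)\le m_\eta+C\eta^2+o_P(1).\tag{9}$$

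On the data side, write $\widehat s(\theta)=n^{-1}\sum_i\omega_{c_i}x_i(y_i-\langle x_i,\theta\rangle)$. W.h.p. this map is $C$-Lipschitz, and
$$0\le\widehat P(\theta,u)-\Big[\mathcal C(\theta)-\eta\langle\widehat s(\theta),u\rangle+\frac\eta2|u|^2\Big]\le C\eta^2|u|^2 .$$
The bracket is at least $\mathcal C(\widehat\theta)+\frac\mu2|\theta-\widehat\theta|^2-\frac\eta2|\widehat s(\theta)|^2$. For small $\eta$, this is at least $\mathcal C(\widehat\theta)-\frac\eta2|\widehat s_\omega|^2-C\eta^2$. Hence $\widehat P(\widehat\theta,\widehat s_\omega)\le\min\widehat P+C\eta^2$. By (9) and the transfer principle, for small $\kappa$,
$$\widehat P(\widehat\theta,\widehat s_\omega)\le m_\eta+C\eta^2\quad\text{w.h.p.}\tag{10}$$

Let $\mathcal B$ be the part of the ball where $|\varphi-\mathbb E\varphi(\theta^*,s_\omega)|\ge\varepsilon$. W.h.p. its distance from $(\theta^*,s_\omega)$ is at least $\varepsilon/2$. For $\eta\le\mu$ and small $\kappa$, (9) and the transfer principle give $\min_{\mathcal B}\widehat P\ge m_\eta+\eta\varepsilon^2/9$ w.h.p. Choose $\eta$ with $C\eta<\varepsilon^2/9$, and then $\kappa$. By (10), $(\widehat\theta,\widehat s_\omega)\notin\mathcal B$ w.h.p.

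*Second claim.* Let $\psi\in\{\pm1\}^k$, $\eta\le1/2$ and $\alpha_c=1+\eta\psi_c$. By (8), on the ball,
$$\sum_c\alpha_cA_c(\theta)+\mathrm{Pen}(\theta)\ge m+\frac\eta2\sum_c\psi_c\pi_c\zeta_c^2\tau_c^2-\frac{\eta^2|s_\psi|^2}{2\mu}-o_P(1).$$
Transfer this bound and evaluate the data objective at $\widehat\theta$. The transfer principle also gives $\mathcal C(\widehat\theta)\le m+\eta^2$ w.h.p. for small $\kappa$. Therefore
$$\sum_c\psi_c\big(|r_{[c]}|^2/n-\pi_c\zeta_c^2\tau_c^2\big)\ge-C\eta\quad\text{w.h.p.}$$
A union bound over the $2^k$ sign patterns completes the proof. ∎

### 5.4 Proof of Theorem 3.1

Let $\widehat\theta^{(i)}$ minimize $\mathcal C$ with the $i$-th summand deleted, and put $e_i=y_i-\langle x_i,\widehat\theta^{(i)}\rangle$. Since $\mu|\widehat\theta^{(i)}|^2\le\sum_{l\neq i}y_l^2/n$, we have $\mathbb Ee_i^4\le C$.

**Lemma 5.4.** *We have $|\widetilde r-e|/\sqrt n\to0$ in probability. There are random numbers $\widehat\omega_c\in[1,C]$ with $n^{-1}\sum_i(e_i-\widehat\omega_{c_i}r_i)^2\approx0$.*

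**Lemma 5.5.** *Uniformly over functions $\psi$ with $\mathbb E\psi(x)^6\le C$,*
$$\mathbb E\Big|\frac1n\sum_i\psi(x_i)e_i^2-\mathbb E\big[\psi(x)(y-\langle x,\widehat\theta\rangle)^2\mid\widehat\theta\,\big]\Big|\to0 .$$

The function $\theta\mapsto(\sum_c\pi_c(\sqrt{R_c(\theta)}-\tau_c)^2)^{1/2}$ is $\sqrt K$-Lipschitz, and its mean at $\theta^*$ tends to zero. Theorem 4.3 and the Cauchy–Schwarz inequality give
$$\sum_c\pi_c|R_c(\widehat\theta)-\tau_c^2|\approx0 .\tag{11}$$

Take $\omega_c=1/\zeta_c$. In the Euclidean norm of $\mathbb R^k$,
$$\big(\widehat\omega_c|r_{[c]}|/\sqrt n\big)_c\approx\big(|e_{[c]}|/\sqrt n\big)_c\approx(\sqrt{\pi_c}\,\tau_c)_c\approx\big(\omega_c|r_{[c]}|/\sqrt n\big)_c .$$
The first relation is Lemma 5.4. The second follows from Lemma 5.5, applied to class indicators, and (11). The third is Theorem 4.3. Thus $n^{-1}\sum_i(\widehat\omega_{c_i}-\omega_{c_i})^2r_i^2\approx0$. Lemma 5.4 and the bound on $\|X\|$ now give $|\widehat\theta^{\rm d}-\widehat\theta-\Omega\widehat s_\omega|\approx0$. By Theorem 4.3 and (3),
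$$\varphi(\widehat\theta^{\rm d})\approx\mathbb E\varphi\big(\theta_0+\Gamma_\kappa^{1/2}g/\sqrt n\big).\tag{12}$$

It remains to remove $\kappa$. Put $\Gamma(\theta)=\mathbb E[(y-\langle x,\theta\rangle)^2\Omega xx^{\mathsf T}\Omega]$, so that $\Gamma=\mathbb E\Gamma(\widehat\theta)$. For $\|A\|\le1$, the variable
$$Y=\big(x^{\mathsf T}\Omega A\Omega x-\mathrm{tr}(A\Omega\Sigma_c\Omega)\big)/n$$
satisfies $\mathbb E|Y|\le C\kappa$ and $\mathbb E|Y|^3\le C$. Hence $\mathbb EY^2\le C\sqrt\kappa$. By duality,
$$\frac1n\|\Gamma(\theta)-\Gamma_\kappa\|_*\le C\kappa^{1/4}(1+|\theta|^2)+C\sum_c\pi_c|R_c(\theta)-\tau_c^2| .$$
By (11) and uniform integrability, both $\|\Gamma(\widehat\theta)-\Gamma_\kappa\|_*/n\approx0$ and $\|\Gamma-\Gamma_\kappa\|_*/n\approx0$. The Powers–Størmer inequality $\|\Gamma^{1/2}-\Gamma_\kappa^{1/2}\|_F^2\le\|\Gamma-\Gamma_\kappa\|_*$ [PS70] lets us replace $\Gamma_\kappa$ by $\Gamma$ in (12). Neither side then depends on $\kappa$, so their difference tends to zero in probability.

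For the variance estimates, $\max_i|\Omega x_i|^2\le Cn$ w.h.p. By Lemma 5.4, replacing $\widetilde r$ by $e$ changes the $\widehat\Gamma_{jj}$ by $o_P(1)$ on average over $j$. Lemma 5.5 with $\psi=(\Omega x)_j^2$ then replaces them by $\Gamma(\widehat\theta)_{jj}$. Finally, $\sum_j|\Gamma(\widehat\theta)_{jj}-\Gamma_{jj}|\le\|\Gamma(\widehat\theta)-\Gamma\|_*=o_P(n)$. ∎

### 5.5 Proofs of Theorems 3.2 and 3.3 and Corollary 3.4

Assumption A gives $1/C\le\Gamma_{jj}\le C$. Apply Theorem 3.1 to averages of Lipschitz approximations of indicator functions. For any deterministic index sets $J$ and either sign, we obtain
$$\sup_{0\le t\le\bar t}\ \frac1p\Big|\sum_{j\in J}\Big[\mathbb 1\{\pm T_j\ge t\}-\Phi\big(\pm\sqrt{n/\Gamma_{jj}}\,\theta_{0,j}-t\big)\Big]\Big|\to0\tag{13}$$
in probability. Uniformity in $t$ follows from monotonicity and the Lipschitz continuity of $\Phi$.

A directional error at threshold $t>0$ requires $T_j\ge t$ with $\theta_{0,j}\le0$, or $T_j\le-t$ with $\theta_{0,j}\ge0$. By (13) there are at most $pG(t)+o_P(p)$ such errors, uniformly in $t$. If anything is selected, then $qR(t_0)\ge pG(t_0)\ge pG(\bar t)$. Hence $\mathrm{FDP}_{\rm dir}\le q+o_P(1)$, which proves Theorem 3.2.

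For the power, let $N\sim\mathsf N(0,1)$. When $\nu>0$, the ratio
$$\rho_\nu(t)=\mathbb P(|\nu+N|\ge t)/G(t)=e^{-\nu^2/2}\,\mathbb E[\cosh(\nu N)\mid|N|\ge t]$$
increases strictly from $1$ to $\infty$. This gives existence and uniqueness of $t_*$.

Since $\sum_j\nu_j^2\le Cp$, every subsequence has a further one along which $t_*$ and the empirical law of the $\nu_j$ converge. Along it, $p^{-1}\sum_j\rho_{\nu_j}$ converges uniformly on $[0,\bar t\,]$. The limit takes the value $1/q>1$, so the limiting law is not the point mass at zero. Consequently the limit is strictly increasing, and $\liminf s_0/p>0$.

By (13), $R(t)/(pG(t))$ has the same limit, so $t_0-t_*\to0$ in probability. Applying (13) to the positive and negative parts of $S$ gives Theorem 3.3.

In Corollary 3.4 we have $pG(t_1)\le pe^{-t_1^2/2}=qs_0/2\le q\sum_{j\in S}\Phi(\nu_j-t_1)$. Thus $t_*\le t_1$, and Theorem 3.3 applies. ∎

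## Appendix A: Proof of Technical Lemmas

### A.1 Proof of Lemma 4.2

Jensen's inequality and $\mathbb Ee^{|x|^2/C}\le e^{Cp}$ give $\mathrm{tr}\,\Sigma_c\le C(p+\log(1/\pi_c))$. Now minimize
$$\sum_c\frac{\pi_c}2\Big(\sqrt{\mathbb ER_c(\theta)}-\mathbb E\langle\xi_c,\theta\rangle\Big)_+^2+\mathbb E\,\mathrm{Pen}(\theta)$$
over square-integrable functions $\theta$ of $(\xi_c)_c$. This functional is continuous and strongly convex, so it has a minimizer $\theta^*$. Comparison with $\theta=0$ gives $\mathbb E|\theta^*|^2\le\mathbb Ey^2/\mu$.

Put $\tau_c^2=\mathbb ER_c(\theta^*)$ and $\zeta_c=(1-\mathbb E\langle\xi_c,\theta^*\rangle/\tau_c)_+$. The first-order condition says that $\theta^*$ solves (1) almost surely. If $\zeta_c=0$, then $\theta^*$ is independent of $\xi_c$, which forces $\zeta_c=1$. Hence all $\zeta_c$ are positive.

The map $b\mapsto\theta^*$ is the $1/\mu$-Lipschitz gradient of a convex function, so $0\preceq B\preceq\mathrm I/\mu$. Stein's identity gives $\mathbb E\langle\xi_c,\theta^*\rangle=\zeta_c\tau_c\mathrm{tr}(\Sigma_cB)/n$. This yields (2) and the stated bounds. ∎

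### A.2 Proof of Lemma 5.1

Let $Y_i\ge0$ be the decrease in $n\mathcal M$ when row $i$ is deleted. The Doob martingale of $n\mathcal M$ has increments $\mathbb E_iY_i-\mathbb E_{i-1}Y_i$. Given the other rows, and up to an arbitrarily small error, $Y_i\le\langle z_i,v\rangle^2$ for some $v\in\mathcal T$ determined by those rows.

The function $\psi(x)=e^{-x}-1+x$ is convex and increasing on $[0,\infty)$, and is at most $\min(x,x^2/2)$. Hence, for $t,M>0$,
$$\log\mathbb E_{i-1}e^{-t(\mathbb E_iY_i-\mathbb E_{i-1}Y_i)}\le\mathbb E_{i-1}\psi(tY_i)\le t^2M/2+t\varpi(M).$$
Choose $M$ with $\varpi(M)\le\varepsilon/4$, take $t=\varepsilon/(2M)$, and apply Chernoff's bound. For $Z^{\rm G}$, use its own integrability modulus. ∎

### A.3 Proof of Lemma 5.3

Given the labels, $\|Z^{\rm G}\|=\sup\sum_c\langle u_c,W_cQ_c^{1/2}v\rangle$. Here $u=(u_c)_c$ and $v$ range over unit vectors, and the $W_c$ are standard Gaussian blocks. Adding $\sum_cN_c|u_c||Q_c^{1/2}v|$, with independent standard normal $N_c$, can only increase the expected supremum. The resulting process has the same variances as
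$$\sum_c\big(|u_c|\langle g_c,Q_c^{1/2}v\rangle+|Q_c^{1/2}v|\langle g_c',u_c\rangle\big),$$
and its covariances are at least as large.

By Slepian's lemma, the conditional mean of $\|Z^{\rm G}\|$ is at most that of $\|V\|+\|\sum_c|g'_c|^2Q_c\|^{1/2}$, where $V$ has columns $Q_c^{1/2}g_c$. Since $\|Q_c\|\le1/\pi_0$, in $L^1$ we have
$$V^{\mathsf T}V=\mathrm{diag}(\mathrm{tr}\,Q_c)+o(n),\qquad\sum_c|g'_c|^2Q_c=n\,\mathbb Ezz^{\mathsf T}+o(n).$$
The conditional variance of $\|Z^{\rm G}\|$ is at most $1/\pi_0$. The bound follows. ∎

### A.4 Proof of Lemma 5.4

*Few coordinates are near the kink.* Put $\gamma=X^{\mathsf T}r/n-\mu\widehat\theta$ and $t=\sqrt n(\widehat\theta+\gamma)$. The optimality conditions say that $\sqrt n\,\widehat\theta=\mathrm{soft}(t)$, the soft thresholding of $t$ at $\lambda$. In the sequence model, define $\gamma^*=\sum_cs_c-\mu\theta^*$ and $t^*=\sqrt n(\theta^*+\gamma^*)$.

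By Lemma 4.2, $\mathrm{Cov}(b)\succeq\mathrm I/(Cn)$. Fix $j$ and condition on the other coordinates of $b$, so that $b_j$ is Gaussian with variance at least $1/(Cn)$. Minimizing (1) over the other coordinates of $\theta$ leaves
$$F(\theta_j)-b_j\theta_j+\lambda|\theta_j|/\sqrt n .$$
Here $F$ is convex and $F(\theta_j)-(K+\mu)\theta_j^2/2$ is concave. So $F'$ is $(K+\mu)$-Lipschitz, and
$$b_j=F'(\theta^*_j)+\gamma_j^* .\tag{14}$$
Thus $\sqrt n\,b_j$ is a $C$-Lipschitz function of $t_j^*$, and $t^*_j$ has density at most $C$. Apply Theorem 4.3 with $\omega\equiv1$ to a Lipschitz bump around $\pm\lambda$. For every sequence $\delta_n\to0$, we obtain
$$\big|\{j:\ ||t_j|-\lambda|\le\delta_n\}\big|=o_P(n).\tag{15}$$

*Deleting one observation.* Fix $i$. Let $t^{(i)}$ be the analogue of $t$ for $\widehat\theta^{(i)}$, and put $A=\mu\mathrm I+n^{-1}\sum_{l\ne i}x_lx_l^{\mathsf T}$. Define $\Pi(t)=A\,\mathrm{soft}(t)+t-\mathrm{soft}(t)$. The two optimality conditions give
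$$\Pi(t)-\Pi(t^{(i)})=x_ir_i/\sqrt n .$$
For any $t',t''$ we have $\Pi(t')-\Pi(t'')=P_J(t'-t'')$. Here $P_J=AJ+\mathrm I-J$, and $J$ is the diagonal matrix of difference quotients of $\mathrm{soft}$, with entries in $[0,1]$.

Since $\langle Jv,P_Jv\rangle\ge\mu|Jv|^2$, we have $\|P_J^{-1}\|\le C(1+\|A\|)$. Put
$$B_J=JP_J^{-1}=(A+J^{-1}-\mathrm I)^{-1},$$
where the last formula extends by continuity to singular $J$. Then $0\preceq B_J\preceq\mathrm I/\mu$, and $B_J$ increases with $J$. If $J$ is the indicator of a set, $B_J$ is the inverse of the corresponding block of $A$, padded with zeros.

Let $J$ be the quotient matrix of the pair $(t,t^{(i)})$, and let $J_I$ be the indicator of $I$. By the identities above and the Sherman–Morrison formula,
$$\widehat\theta-\widehat\theta^{(i)}=\frac{B_Jx_ir_i}n,\qquad e_i=r_i\Big(1+\frac{x_i^{\mathsf T}B_Jx_i}n\Big),\qquad\widetilde r_i=r_i\Big(1+\frac{x_i^{\mathsf T}B_{J_I}x_i}n\Big).\tag{16}$$
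In particular $|r_i|\le|e_i|$ and $|t-t^{(i)}|=O_P(1)$. Hence (15) also holds for $t^{(i)}$.

*The change is small in every coordinate.* Let $J_0$ be the indicator of $\{j:|t_j^{(i)}|>\lambda\}$, and put $\Delta=P_{J_0}^{-1}x_ir_i/\sqrt n$. The matrix $P_{J_0}$ is independent of $x_i$, so subgaussianity gives $\|\Delta\|_\infty<n^{-1/3}$ w.h.p.

The set $E=\{j:||t_j^{(i)}|-\lambda|\le n^{-1/3}\}$ is independent of $x_i$ and has size $o_P(n)$, so $|\Delta_E|=o_P(1)$. Outside $E$, no coordinate crosses a kink between $t^{(i)}$ and $t^{(i)}+\Delta$. Therefore, w.h.p.,
$$|\Pi(t^{(i)}+\Delta)-\Pi(t)|\le C|\Delta_E| .$$
It follows that $|t-t^{(i)}-\Delta|=o_P(1)$. Hence $\|t-t^{(i)}\|_\infty<\delta_n$ w.h.p., for some deterministic $\delta_n\to0$.

*Conclusion.* Let $J_\pm$ be the indicators of $\{j:|t^{(i)}_j|>\lambda\mp\delta_n\}$. W.h.p. the matrices $J$, $J_I$ and $J_0$ all lie between $J_-$ and $J_+$; an undefined quotient is set equal to the entry of $J_0$. The matrix $B_{J_+}-B_{J_-}$ is positive semidefinite, bounded, independent of $x_i$, and of rank $o_P(n)$. Both multipliers in (16) thus equal $1+x_i^{\mathsf T}B_{J_0}x_i/n+o_P(1)$.

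By the definition of the defect, $x_i^{\mathsf T}B_{J_0}x_i/n$ is within $C\kappa$ of $\mathrm{tr}(\Sigma_{c_i}B_{J_0})/n$ in $L^1$. Let $\widehat B$ be $(X_I^{\mathsf T}X_I/n+\mu\mathrm I)^{-1}$ padded with zeros, and put $\widehat\omega_c=1+\mathrm{tr}(\Sigma_c\widehat B)/n$. The difference $\widehat B-B_{J_0}$ is bounded and has rank $o_P(n)$.

We conclude that $\widetilde r_i-e_i=o_P(1)$ and $e_i-\widehat\omega_{c_i}r_i\approx0$. Both quantities have bounded third moments by (16). Exchangeability of the observations completes the proof. ∎

### A.5 Proof of Lemma 5.5

By Hölder's inequality, $\psi(x_i)e_i^2$ has a bounded moment of order $3/2$. We may therefore replace $\psi$ by a bounded function, and the square by a bounded Lipschitz function.

Let $Y_i$ be the $i$-th summand minus its conditional mean given the other observations. Let $Y_i^{(l)}$ be the same quantity with observation $l\neq i$ also deleted. By (16), deleting an observation moves the fit by $O(n^{-1/2})$ in $L^1$. Since $Y_l$ has conditional mean zero and $Y_i^{(l)}$ does not involve observation $l$,
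$$\mathbb E[Y_iY_l]=\mathbb E[(Y_i-Y_i^{(l)})Y_l]=O(n^{-1/2}).$$
Thus $n^{-1}\sum_iY_i\to0$ in $L^2$. The same stability bound lets us replace $\widehat\theta^{(i)}$ by $\widehat\theta$ in the conditional means. ∎

### A.6 Proof of Proposition 3.5

Let $p=n$ be a multiple of $m\ge2$. Divide the coordinates into blocks of size $m$, and let $P$ be the projection that averages within blocks. Draw $c$ uniformly from $\{1,2\}$, and then $x\sim\mathsf N(0,\Sigma_c)$, where
$$\Sigma_1=1.6\,\mathrm I+0.2P,\qquad\Sigma_2=0.4\,\mathrm I-0.2P .$$
Then $\Sigma=\mathrm I$. Let $\theta_0$ have $s_0=\lfloor\epsilon p\rfloor$ nonzero entries, all equal to $s_0^{-1/2}$ and in distinct blocks.

This label has defect $O(n^{-1/2})$, and $R_c\ge1$. Lemma 4.2 and Theorem 4.3 used the form $c=c(x)$ only to bound $R_c$ from below. They therefore apply, with convergence in probability and with constants independent of $m$ and $\epsilon$.

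By (14), $\theta^*_j=0$ only when $b_j$ lies in an interval of length $2\lambda/\sqrt n$. Outside that interval, $\partial\theta_j^*/\partial b_j\ge1/C$. Hence $\mathrm{tr}\,B\ge n/C$. Since $\Sigma_1-\Sigma_2\succeq\mathrm I$, equation (2) gives $\zeta_2-\zeta_1\ge1/C$.

Write $H=\mu\mathrm I+\frac12(\zeta_1\Sigma_1+\zeta_2\Sigma_2)=\alpha\mathrm I+\alpha'P$, where $\alpha'=0.1(\zeta_1-\zeta_2)$. The optimality condition for (1) is
$$\theta^*=\theta_0-\mu H^{-1}\theta_0+H^{-1}(b-\gamma^*).$$
Each coordinate of the last term has second moment at most $C/n$. At each of the $(m-1)s_0$ null coordinates that share a block with a signal, the first two terms sum to
$$\frac{\mu\alpha'}{m\,\alpha(\alpha+\alpha')\sqrt{s_0}} .$$
For small $\epsilon$, Theorem 4.3 now shows that w.h.p. at least a third of these nulls satisfy $\sqrt n|\widehat\theta_j|\ge1/(Cm\sqrt\epsilon)$.

On the support of $\widehat\theta$, the vector $X^{\mathsf T}r$ has the same signs as $\widehat\theta$. The statistics of these nulls are therefore at least $t_\epsilon=1/(CLm\sqrt\epsilon)$ in absolute value, for every $\omega\ge0$. For small $\epsilon$ we have $pG(t_\epsilon)\le qs_0/3$, so all of them are selected. There are at most $s_0$ true discoveries, so the false discovery proportion is at least $(m-1)/(m+2)$. Choose $m$ large and then $\epsilon$ small. ∎
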